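\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\HH}{\mathbb{H}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\St}{\mathcal{S}}
\newcommand{\Ker}{\mathcal{N}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\sU}{\mathsf{U}}
\newcommand{\sa}{\mathsf{a}}
\newcommand{\dd}{\mathrm{d}}

\begin{document}

\title[Fast diffusion on cocompact manifolds]{Fast diffusion on manifolds with a cocompact group of isometries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study nonnegative solutions to the fast diffusion equation $u_t=\Delta(u^m)$ on a noncompact Riemannian manifold whose isometries act cocompactly. The data have no symmetry. If $N$ is the dimension of the manifold, $D$ is its dimension at infinity and $\frac{N-2}{N+2}<m<\frac{D-2}{D+2}$, we prove that at the extinction time the solution converges in relative error, with all its spatial derivatives and with a rate, to a single separable solution. This covers all $m\in(\frac{N-2}{N+2},1)$ on every symmetric space of noncompact type, and on every regular covering of a closed manifold whose deck group is not virtually nilpotent. A global Harnack principle in terms of the Green function follows. No symmetry, uniqueness or nondegeneracy of the stationary profiles is needed: the proof rests on a one-sided \L ojasiewicz--Simon inequality which survives the loss of compactness. Pinched negative curvature cannot replace cocompactness. Indeed, there are metrics arbitrarily close to the hyperbolic one for which every rescaled solution escapes to infinity.
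\end{abstract}

\maketitle

\section{Introduction and preliminaries}\label{sec:intro}

This paper describes how solutions to the \emph{fast diffusion equation}
\begin{equation}\label{FDE}
\begin{cases}
u_t=\Delta(u^m) & \text{on } M\times(0,\infty),\\
u=u_0\ge0 & \text{on } M\times\{0\}
\end{cases}
\end{equation}
vanish at their \emph{extinction time} $T=\inf\{t>0:u(t)\equiv0\}$. Here $M$ is a smooth, connected, complete, noncompact Riemannian manifold without boundary, of dimension $N\ge2$. We fix a point $o\in M$ and consider two assumptions.
\begin{itemize}
\item[(C)] The isometries of $M$ act \emph{cocompactly}: the images under isometries of some ball $B(o,R_0)$ cover $M$.
\item[(S)] There is $D\in(N,\infty]$, the \emph{dimension at infinity}, such that
\[
\|f\|_\sigma\le C_\sigma\|\nabla f\|_2\qquad\forall f\in C_c^\infty(M),\quad\forall\sigma\in\Big(\frac{2D}{D-2},\frac{2N}{N-2}\Big).
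\]
\end{itemize}
The exponent and the datum are required to satisfy
\begin{gather}
m_s:=\frac{N-2}{N+2}<m<\frac{D-2}{D+2},\label{range}\\
0\not\equiv u_0\in L^q(M)\quad\text{for some } q\ge1 \text{ with }\ \frac{N(1-m)}2<q<\frac{D(1-m)}2 .\label{data}
\end{gather}
Expressions with $D=\infty$ or $N=2$ are read as limits. The value $q=1+m$ is always allowed.

Under (C), assumption (S) holds with $D=\infty$ whenever the $L^2$ spectrum of $-\Delta$ is bounded away from zero. This is so for all symmetric spaces of noncompact type, of any rank, for Damek--Ricci spaces, and for universal coverings of closed negatively curved manifolds. A spectral gap is not necessary, however. Suppose that $M$ is a regular covering of a closed manifold, or a unimodular Lie group with a left-invariant metric, and that $\operatorname{Vol}B(o,r)\ge cr^d$ for $r\ge1$, where $d>N$. Then the inequality in (S) holds for $\frac{2d}{d-2}\le\sigma<\frac{2N}{N-2}$, see \cite{CSC,VSC}. A finitely generated group that is not virtually nilpotent grows faster than any power \cite{Gr,DW}, so $D=\infty$ for every covering with such a deck group.

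On bounded Euclidean domains, with Dirichlet conditions and $m>m_s$, extinction is well understood. Berryman and Holland \cite{BH} proved that rescaled solutions approach positive solutions of a Lane--Emden equation along subsequences. A global Harnack principle was obtained in \cite{DKV}, uniqueness of the limit in \cite{FS}, convergence in relative error in \cite{BGV2}, and rates in \cite{BF,JX,CMS}. The compactness of the Sobolev embedding underlies all of this theory.

On Cartan--Hadamard manifolds with a spectral gap, finite-time extinction was proved by Bonforte, Grillo and V\'azquez \cite{BGV1}. The extinction profile was found by Grillo and Muratori \cite{GM} for \emph{radial} data on the hyperbolic space $\HH^N$. Rates of convergence, still for radial data, were added by Bhakta, Ganguly, Karmakar and Mazumdar \cite{BGKM}. Radial symmetry restores compactness, and it singles out one profile thanks to the uniqueness theorem of Mancini and Sandeep \cite{MS}. Whether a nonradial solution selects a profile was left open in \cite{GM}. In the present setting the rescaled solution might drift away, or split into pieces that move apart. Moreover, no classification of the positive solutions to
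\begin{equation}\label{LE}
-\Delta V=V^{1/m}\qquad\text{on } M
\end{equation}
is available, and the moving plane method cannot be used in general.

We prove that a single profile is selected nevertheless. A solution to \eqref{LE} is said to have \emph{finite energy} if it lies in the completion $H$ of $C^\infty_c(M)$ with respect to $\|\nabla\cdot\|_2$. The notion of solution to \eqref{FDE} is recalled in Section \ref{sub:prel}.

\begin{thm}[convergence in relative error, with derivatives]\label{T1}
Assume {\rm(C)}, {\rm(S)}, \eqref{range} and \eqref{data}. Then the solution $u$ to \eqref{FDE} has an extinction time $T\in(0,\infty)$, and there are a positive finite energy solution $V$ to \eqref{LE} and a number $\gamma>0$ with the following property. If
\[
\mathcal V(x,t)=\big[(1-m)(T-t)\big]^{\frac1{1-m}}\,V^{\frac1m}(x),
\]
then for every integer $k\ge0$ there is $C_k>0$ such that
\begin{equation}\label{main}
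\Big\|\nabla^k\Big(\frac{u(t)}{\mathcal V(t)}-1\Big)\Big\|_\infty\le C_k\,\Big|\log\Big(1-\frac tT\Big)\Big|^{-\gamma}\qquad\forall t\in[T/2,T).
\end{equation}
\end{thm}

The constants depend on $M$, $m$ and $u_0$, and $\gamma$ is not explicit. If $V$ is nondegenerate in the Morse--Bott sense, the logarithm can be replaced by a power of $T-t$ (Remark \ref{rem:exp}). For $M=\HH^N$ the assumptions on $m$ and $q$ are those of \cite{GM}, and by \cite{MS} the profile is radial about some point, which is thus selected by the datum.

The spatial behaviour of solutions is governed by the minimal positive Green function $G$ of $-\Delta$. We set $\widehat G=\min\{1,G(o,\cdot)\}$.

\begin{thm}[global Harnack principle and bounds for derivatives]\label{T2}
Under the assumptions of Theorem \ref{T1}, for all $\varepsilon\in(0,T)$ and all integers $k\ge0$ there are $c,C>0$ such that
\begin{equation}\label{GHP}
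u\ge c\,(T-t)^{\frac1{1-m}}\,\widehat G^{\frac1m},\qquad
|\nabla^ku|\le C\,(T-t)^{\frac1{1-m}}\,\widehat G^{\frac1m}\qquad\text{on } M\times[\varepsilon,T).
\end{equation}
\end{thm}

It was also asked in \cite{GM} whether distinct ordered data can have the same extinction time. They cannot.

\begin{cor}[strict monotonicity of the extinction time]\label{C1}
Assume {\rm(C)}, {\rm(S)} and \eqref{range}. If $u_0\le\tilde u_0$ both satisfy \eqref{data} and have the same extinction time, then $u_0=\tilde u_0$.
\end{cor}

One might expect Theorem \ref{T1} to hold on every Cartan--Hadamard manifold of pinched negative curvature. This is false, even for small perturbations of $\HH^N$.

\begin{thm}[escape to infinity without cocompactness]\label{T3}
Let $m\in(m_s,1)$. There are metrics $\mathsf h_\epsilon$ on $\HH^N$, which converge to the hyperbolic metric uniformly with all covariant derivatives as $\epsilon\to0$ and satisfy {\rm(S)} with $D=\infty$, such that the following holds for small $\epsilon>0$. Equation \eqref{LE} has no positive finite energy solution, and for \emph{every} datum as in \eqref{data}
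\[
(T-t)^{-\frac1{1-m}}u(t)\to0\quad\text{in } L^{1+m}_{\rm loc}\ \text{ as } t\to T^-,
\]
while the $L^{1+m}$ norm of the same function stays between two positive constants.
\end{thm}

The main step towards Theorem \ref{T1} is a gradient inequality for the energy $J$ associated with \eqref{LE}. For every level $\ell>0$ there is $\theta>0$ such that
\begin{equation}\label{LSintro}
J(v)-\ell\le\|J'(v)\|^{1+\theta}\qquad\text{for all } v\ge0 \text{ with } J(v)\le\ell+\theta .
\end{equation}
Unlike the classical inequality of Simon \cite{Si}, this is not a local statement: $v$ may consist of several distant, possibly degenerate, profiles. It has no absolute value on the left. The interaction of distant \emph{positive} profiles lowers the energy, so it can absorb the error terms, and its size need not be computed. Since the energy of the flow approaches its limit from above, \eqref{LSintro} is enough to show that the rescaled orbit has finite length. This excludes drifting and splitting at once.

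The plan of proving a gradient inequality along noncompact sequences, with the help of the sign of the interaction, is taken from Brendle's work on the Yamabe flow on closed manifolds \cite{Br}. The role of that sign goes back to \cite{BC}, and the plan was applied to critical fast diffusion on bounded domains in \cite{JX}. In those papers the parts that are lost in the limit are explicit Euclidean bubbles. Here each of them is an unknown solution to \eqref{LE}, with unknown kernel. For the semilinear heat equation on $\mathbb R^N$, convergence to one steady state was proved in \cite{CDE,BJP}, where the radial symmetry of steady states is available.

\begin{rem}\label{rem:sharp}
Neither endpoint can be added to \eqref{range}. For $m=m_s$ and $N\ge3$ there is no positive finite energy solution to \eqref{LE} on $\HH^N$ \cite{MS}. For $m=\frac{D-2}{D+2}$ there is none on the Riemannian Heisenberg group (Remark \ref{rem:heis}). Furthermore, on a regular covering of a closed manifold, the conclusion of Theorem \ref{T1} holds for all $m\in(m_s,1)$ and all nontrivial $0\le u_0\in C_c(M)$ \emph{if and only if} the deck group is not virtually nilpotent (Remark \ref{rem:nilp}).
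\end{rem}

\subsection{Preliminaries}\label{sub:prel}
Throughout, $p=1/m$, and integrals are taken over $M$ with respect to the Riemannian measure. We write $\langle f,f'\rangle=\int\nabla f\cdot\nabla f'$ and $\|f\|=\|\nabla f\|_2$ on $H$. Condition \eqref{range} says that $\sigma=p+1$ is admissible in (S), so that for some $S>0$
\begin{equation}\label{Sob}
S\|f\|_{p+1}^2\le\|f\|^2\qquad\forall f\in H.
\end{equation}
By duality $L^{1+m}\subset H^*$. The inverse $\G:H^*\to H$ of $-\Delta$ preserves order and has kernel $G$. The functional
\[
J(v)=\frac12\|v\|^2-\frac1{p+1}\int|v|^{p+1}
\]
is of class $C^2$ on $H$, and we identify its differential with $J'(v)=v-\G(|v|^{p-1}v)\in H$.

Equation \eqref{FDE} is the gradient flow in $H^*$ of the convex functional $\frac1{1+m}\|u\|_{1+m}^{1+m}$. By \cite[Ch.~III]{Bz}, every $0\le u_0\in L^{1+m}$ generates a unique \emph{energy solution} $u\in C([0,\infty);L^{1+m})$. It is locally Lipschitz with values in $H^*$ for $t>0$. For every $t>0$ one has $u^m(t)\in H$, and $\Delta u^m(t)$ is the right derivative of $u$ in $H^*$ and is right continuous. The flow is a contraction in $H^*$. It preserves order because its resolvent does, as one sees by testing the difference of two resolvent equations with $(u_1^m-u_2^m)_+$.

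Let $\kappa=4m/(1+m)^2$, so that $(a-b)(a^m-b^m)\ge\kappa\big(a^{\frac{1+m}2}-b^{\frac{1+m}2}\big)^2$ for $a,b\ge0$. Use this to estimate the time derivative of $\frac12\|u(t+h)-u(t)\|_{H^*}^2$, integrate, divide by $h^2$ and let $h\downarrow0$. The result is
\begin{equation}\label{EI}
\frac12\|u^m(t_2)\|^2+\kappa\int_{t_1}^{t_2}\big\|\partial_tu^{\frac{1+m}2}\big\|_2^2\,\dd t\le\frac12\|u^m(t_1)\|^2\qquad\forall\,0<t_1<t_2 .
\end{equation}
By H\"older's inequality, $u\in H^1_{\rm loc}((0,\infty);L^{1+m})$. Hence the equation can be tested with elements of $H$, and the chain rule applies to $C^1$ functionals on $L^{1+m}$.

For data as in \eqref{data}, the solution is defined, as usual, to be the increasing limit of the energy solutions $u_n$ with data $\min\{u_0,n\}\chi_{B(o,n)}$.

\begin{lem}\label{L:data}
Assume {\rm(S)}, \eqref{range} and \eqref{data}. For every $t>0$ one has $u(t)\in L^{1+m}$, and $u(t+\cdot)$ is an energy solution.
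\end{lem}

\begin{proof}
By monotone convergence and contractivity it suffices to bound $\|u_n(t)\|_{1+m}$ uniformly in $n$. Let $b$ be Lipschitz and nondecreasing with $b(0)=0$, and set $B(s)=\int_0^sb(\xi^m)\,\dd\xi$, $\tilde b(s)=\int_0^s\sqrt{b'}$. Testing with $b(u_n^m)$ gives, for $\sigma$ as in (S) and $0\le s<t$,
\begin{equation}\label{entropy}
\int B(u_n(t))+C_\sigma^{-2}\int_s^t\|\tilde b(u_n^m)\|_\sigma^2\le\int B(u_n(s)).
\end{equation}
By monotone approximation, all $L^r$ norms with $r\ge1$ are nonincreasing, and \eqref{entropy} holds for $b(s)=s^{p(r-1)}$, $r>1$. Therefore
\[
\|u_n(t)\|_{r'}^{r+m-1}\le\frac C{t-s}\|u_n(s)\|_r^r\qquad\text{if } r'=\tfrac\sigma2(r+m-1)\ge1 .
\]
The value $\sigma=2r/(r+m-1)$, for which $r'=r$, lies in the open interval in (S) exactly when $N(1-m)<2r<D(1-m)$. For such $r>1$ we can thus reach every $r'$ in a neighbourhood of $r$, of locally uniform size. If $q>1$, finitely many steps lead from $q$ to $1+m$.

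If $q=1$, choose an admissible $\sigma>2/m$ and $\epsilon>0$ such that $r=\sigma(m-\epsilon)/2>1$. Apply \eqref{entropy} with $b'(s)=s^{-1-\epsilon p}\chi_{\{s>1\}}$. Then $B(s)\le Cs$, and $\tilde b(u_n^m)$ is a multiple of $(u_n^{(m-\epsilon)/2}-1)_+$. Together with the $L^1$ bound this controls $\|u_n(t)\|_r$, and we are back in the previous case.
\end{proof}

The datum is attained in $L^q$, because $u\ge u_n$ and $\|u(t)\|_q\le\|u_0\|_q$. For $\mu\ge1$ the function $\mu^{1/(1-m)}u(t/\mu)$ is a solution with a larger datum. This gives the B\'enilan--Crandall inequality \cite{BeCr}
\begin{equation}\label{BC}
u(t)\ge(t/t_1)^{\frac1{1-m}}\,u(t_1)\qquad\forall\,0<t<t_1 .
\end{equation}

\subsection{Plan of the paper}
Section \ref{sec:stat} studies $J$ near one stationary profile. Inequality \eqref{LSintro} is proved in Section \ref{sec:LS}, and in Section \ref{sec:conv} it yields strong convergence of the rescaled solution. Section \ref{sec:rel} upgrades this to convergence in relative error. Derivatives are treated in Section \ref{sec:der}, where the proofs of Theorems \ref{T1} and \ref{T2} and of Corollary \ref{C1} are completed. Theorem \ref{T3} and the claims in Remark \ref{rem:sharp} are proved in Section \ref{sec:no}.

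\section{Stationary profiles}\label{sec:stat}

Let $\St$ be the set of nonnegative, nonzero solutions $V\in H$ to \eqref{LE}. By \eqref{Sob},
\begin{equation}\label{quantum}
\|V\|^2=\|V\|_{p+1}^{p+1}\ge S^{\frac{p+1}{p-1}}\qquad\forall V\in\St .
\end{equation}
For $V\in\St$ we set
\[
Kf=p\,\G(V^{p-1}f),\qquad\Ker=\ker(I-K)\subset H,
\]
and we denote by $P$ the orthogonal projection onto $\Ker$. The functional $J$ need not be analytic on $H$, but it is analytic near $V$ in the Banach space
\[
X=\{f\in H:f/V\in L^\infty\},\qquad\|f\|_X=\|f\|+\|f/V\|_\infty .
\]
In this section we carry out the Lyapunov--Schmidt reduction of \cite{Si} (see also \cite{FS,Ch}) in $X$. The only assumption used is \eqref{Sob}.

\begin{pro}\label{P:red}
Let $V\in\St$. Then $\Ker$ is a finite-dimensional subspace of $X$. There are a closed ball $\mathcal B\subset\Ker$ centred at $0$, an analytic map $\sU:\mathcal B\to X$ with $\sU(0)=V$, and constants $\theta\in(0,1]$, $C>0$ such that, for all $z\in\mathcal B$,
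\begin{gather}
\tfrac12V\le\sU(z)\le2V,\qquad P(\sU(z)-V)=z,\qquad\sa(z):=J'(\sU(z))\in\Ker,\label{red1}\\
|J(\sU(z))-J(V)|\le C\|\sa(z)\|^{1+\theta}.\label{red2}
\end{gather}
Moreover, for $\zeta\in\Ker$ the function $Z=\sU'(z)\zeta$ satisfies
\begin{equation}\label{red3}
\|Z\|_X\le C\|\zeta\|,\qquad PZ=\zeta,\qquad Z-p\,\G(\sU(z)^{p-1}Z)\in\Ker .
\end{equation}
\end{pro}

All the pointwise information we need comes from one De Giorgi--Stampacchia iteration.

\begin{lem}\label{L:DG}
Let $h$ be a positive constant, or a positive superharmonic function in $H$. Let $f\in H$ satisfy $-\Delta f=\varphi\in L^{1+m}$, where $\varphi\le bf^p$ a.e.\ in $\{f>h\}$ for some constant $b>0$. Then $f\le Ch$ for some $C>0$.
\end{lem}

\begin{proof}
For $A\ge1$ let $y=(f-Ah)_+$ and $\phi(A)=\int_{\{f>Ah\}}f^{p+1}$. Then
\[
S\|y\|_{p+1}^2\le\|y\|^2\le\int\varphi y\le b\,\phi(A)^{\frac p{p+1}}\|y\|_{p+1}.
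\]
If $B>A$, then $y\ge(1-A/B)f$ on $\{f>Bh\}$, so that
\[
\phi(B)\le(b/S)^{p+1}(1-A/B)^{-p-1}\phi(A)^p .
\]
The numbers $\phi_j=\phi(A(2-2^{-j}))$ therefore satisfy $\phi_{j+1}\le C2^{(p+1)j}\phi_j^p$, with $C$ independent of $A$. Since $p>1$, they tend to zero if $\phi(A)$ is small enough, which is the case for large $A$. Then $f\le2Ah$.
\end{proof}

\begin{lem}\label{L:V}
Every $V\in\St$ is smooth and positive, and $c\,\widehat G\le V\le C\,\widehat G$ for some $c,C>0$.
\end{lem}

\begin{proof}
Lemma \ref{L:DG} with $h=1$ shows that $V$ is bounded. Elliptic regularity and the strong maximum principle show that it is smooth and positive. Take $0\le\chi\in C_c^\infty(M)$ with $\chi\not\equiv0$, and let $h=\G\chi$. By the local Harnack inequality for $G(x,\cdot)$, the function $h$ is comparable to $\widehat G$. Since $V^p\ge c\chi$, we have $V\ge ch$. Lemma \ref{L:DG} gives $V\le Ch$.
\end{proof}

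\begin{proof}[Proof of Proposition \ref{P:red}]
We have $\langle Kf,f'\rangle=p\int V^{p-1}ff'$, and $V^{p-1}$ is bounded and belongs to $L^{(p+1)/(p-1)}$. By Rellich's theorem and H\"older's inequality, $K$ is compact and self-adjoint on $H$. Hence $\dim\Ker<\infty$, and $I-K$ is invertible on $\Ker^\perp$.

Next, if $f\in H$ and $f-Kf\in X$, then $f\in X$. Indeed $f_1=Kf$ satisfies $-\Delta f_1\le pV^{p-1}(f_1+CV)$, and the right-hand side is at most $bf_1^p$ on $\{f_1>V\}$. Lemma \ref{L:DG} gives $f_1\le CV$, and the same argument applies to $-f$. In particular $\Ker\subset X$.

Since $\G V^p=V$, the map $\phi\mapsto\G(V^p\phi)$ is bounded from $L^\infty$ to $X$. Thus $K$ is bounded on $X$, and $I-K$ is an isomorphism of $X\cap\Ker^\perp$ by the previous paragraph. Expanding $(1+\phi)^p$ and $(1+\phi)^{p+1}$ in power series, we also see that $J':X\to X$ and $J:X\to\mathbb R$ are analytic near $V$. By the analytic implicit function theorem, for small $z\in\Ker$ the equation $(I-P)J'(V+z+\omega)=0$ has a small solution $\omega(z)\in X\cap\Ker^\perp$, analytic in $z$, with $\omega(0)=0$. Then $\sU(z)=V+z+\omega(z)$ satisfies \eqref{red1} on a small ball, and \eqref{red3} follows by differentiation.

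Finally, the analytic function $j(z)=J(\sU(z))$ has differential $\zeta\mapsto\langle\sa(z),Z\rangle=\langle\sa(z),\zeta\rangle$. So its gradient is $\sa$, and \eqref{red2} is the \L ojasiewicz gradient inequality \cite{Lo} for $j$ at $0$, on a possibly smaller ball.
\end{proof}

\section{Estimates from above for the energy}\label{sec:LS}

We now come to the central estimate of the paper.

\begin{pro}\label{P:LS}
Assume {\rm(C)}, {\rm(S)} and \eqref{range}. For every $\ell>0$ there is $\theta\in(0,1)$ such that
\[
J(v)-\ell\le\|J'(v)\|^{1+\theta}
\]
for all nonnegative $v\in H$ with $J(v)\le\ell+\theta$.
\end{pro}

An isometry $g$ acts on functions by $gf=f\circ g^{-1}$. This action is unitary on $H$ and commutes with $\G$ and $J'$. We call sequences of isometries $g_{1,n},\dots,g_{k,n}$ \emph{diverging} if $d(g_{i,n}o,g_{j,n}o)\to\infty$ for $i\ne j$. In that case, for $i\neq j$ and for $f,f_j\in H$ with $f_j\ge0$,
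\begin{equation}\label{sep}
g_{i,n}^{-1}g_{j,n}f\rightharpoonup0\ \text{ in } H,\qquad
\Big(\sum_jg_{j,n}f_j\Big)^r-\sum_j(g_{j,n}f_j)^r\to0\ \text{ in } L^{\frac{p+1}r}\quad(0<r\le p+1).
\end{equation}
Both facts are clear for compactly supported functions. They follow in general, uniformly on compact subsets of $H$, by density, since $f\mapsto|f|^r$ is uniformly continuous from bounded subsets of $L^{p+1}$ to $L^{(p+1)/r}$.

The first lemma is a concentration-compactness statement of a standard kind (compare \cite{Li,BS,CMMT,ST}). We prove it because no Poincar\'e inequality is assumed here.

\begin{lem}\label{L:PS}
Assume {\rm(C)}, {\rm(S)} and \eqref{range}. Let $v_n\ge0$ be bounded in $H$, with $J'(v_n)\to0$. Along a subsequence there are $k\ge0$, profiles $V_1,\dots,V_k\in\St$ and diverging sequences of isometries such that
\begin{equation}\label{decomp}
\Big\|v_n-\sum_{j=1}^kg_{j,n}V_j\Big\|\to0 .
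\end{equation}
In particular $J(v_n)\to\sum_jJ(V_j)$.
\end{lem}

\begin{proof}
By (C), $M$ has bounded geometry. Cover it by balls $B_i$ of a fixed small radius, with bounded overlap, and fix $\sigma<p+1$ as in (S). The local Sobolev inequalities
\[
\|f\|_{L^{p+1}(B_i)}\le C\big(\|\nabla f\|_{L^2(B_i)}+\|f\|_{L^\sigma(B_i)}\big)
\]
hold uniformly in $i$. Raising them to the power $\sigma>2$ and summing, we obtain
\begin{equation}\label{Lions}
\|f\|_{p+1}^{p+1}\le C\|f\|^\sigma\sup_i\|f\|_{L^{p+1}(B_i)}^{p+1-\sigma}\qquad\forall f\in H.
\end{equation}
Suppose that $k\ge0$ diverging sequences have been found with $g_{j,n}^{-1}v_n\rightharpoonup V_j\in\St$, and put $r_n=v_n-\sum_jg_{j,n}V_j$. If $r_n\not\to0$ in $L^{p+1}$, then \eqref{Lions}, (C) and Rellich's theorem give isometries $g_{k+1,n}$ such that $g_{k+1,n}^{-1}r_n\rightharpoonup V_{k+1}\ne0$ along a subsequence. For $j\le k$ we have $g_{j,n}^{-1}r_n\to0$ in $L^{p+1}_{\rm loc}$, so the new sequence diverges from the old ones. Hence $V_{k+1}$ is also the weak limit of $g_{k+1,n}^{-1}v_n$, and it belongs to $\St$.

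Since $\|r_n\|^2=\|v_n\|^2-\sum_j\|V_j\|^2+o(1)$, by \eqref{quantum} the process stops. At that point $r_n\to0$ in $L^{p+1}$, and by \eqref{sep}
\[
r_n=J'(v_n)+\G\Big(v_n^p-\sum_j(g_{j,n}V_j)^p\Big)\to0\quad\text{in } H.\qedhere
\]
\end{proof}

In the next two lemmas only \eqref{Sob} is assumed. We fix $k\ge1$, profiles $V_1,\dots,V_k\in\St$ and diverging sequences $g_j=g_{j,n}$, and we usually omit the index $n$. The objects associated with $V_j$ in Section \ref{sec:stat} are denoted by $K_j$, $\Ker_j$, $P_j$, $\mathcal B_j$, $\sU_j$, $\sa_j$, $\theta_j$. We set
\[
L=I-\sum_jg_jK_jg_j^{-1},
\]
and we let $\Pi$ be the orthogonal projection onto $\big(\sum_jg_j\Ker_j\big)^\perp$.

\begin{lem}\label{L:lin}
There is $C>0$ such that, for large $n$, $\|w\|\le C\|\Pi Lw\|$ whenever $w=\Pi w$.
\end{lem}

\begin{proof}
Otherwise, along a subsequence, there are unit vectors $w_n=\Pi w_n$ with $\Pi Lw_n\to0$. By \eqref{sep} and the compactness of the $K_i$,
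\begin{equation}\label{Lg}
\|Lg_jf-g_j(I-K_j)f\|\to0\qquad\forall f\in H.
\end{equation}
Take $f\in\Ker_j$ in \eqref{Lg}. Since $L$ is self-adjoint and the spaces $g_j\Ker_j$ are asymptotically orthogonal, we get $(I-\Pi)Lw_n\to0$, and hence $Lw_n\to0$. We may assume that $g_j^{-1}w_n\rightharpoonup w^j\in\Ker_j^\perp$. Pairing \eqref{Lg} with $w_n$ gives $(I-K_j)w^j=0$, so $w^j=0$. Then $K_jg_j^{-1}w_n\to0$ for every $j$, and $w_n=Lw_n+o(1)\to0$, a contradiction.
\end{proof}

\begin{lem}\label{L:multi}
Let $0\le v_n\in H$ satisfy \eqref{decomp}, and let $\theta=\min_j\theta_j$. There is $C>0$ such that, for large $n$,
\[
J(v_n)-\sum_{j=1}^kJ(V_j)\le C\|J'(v_n)\|^{1+\theta}.
\]
\end{lem}

\begin{proof}
Write $v=v_n$ and $\delta=\|J'(v)\|$. By \eqref{decomp} and \eqref{sep}, $\delta\to0$. Below, $C$ and $c$ are positive and independent of $n$.

\smallskip
\emph{Step 1: choice of the parameters.} We look for $z_j\in\mathcal B_j$ such that $w=v-\sum_jg_j\sU_j(z_j)$ satisfies $w=\Pi w$. By \eqref{red1}, this is the fixed point problem
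\[
z_j=P_jg_j^{-1}\Big(v-\sum_ig_iV_i\Big)-\sum_{i\ne j}P_jg_j^{-1}g_i\big(\sU_i(z_i)-V_i\big),\qquad j=1,\dots,k .
\]
The right-hand sides are continuous on $\prod_j\mathcal B_j$ and tend to zero uniformly there. By Brouwer's theorem a solution exists for large $n$. It satisfies $z_j\to0$, so $\|w\|\to0$. Define
\begin{gather*}
U_j=g_j\sU_j(z_j),\qquad U=\sum_jU_j,\qquad a_j=J'(U_j)\in g_j\Ker_j,\\
R=U^p-\sum_jU_j^p,\qquad \I=\int\Big(U^{p+1}-\sum_jU_j^{p+1}\Big)\ge0 .
\end{gather*}
Then $\|a_j\|\to0$, $\I\to0$ by \eqref{sep}, and
\begin{equation}\label{Jv}
J'(U)=\sum_ja_j-\G R,\qquad J'(v)=J'(U)+w-\G(v^p-U^p).
\end{equation}

\smallskip
\emph{Step 2: the interaction lowers the energy.} Since all the $U_j$ are positive,
\begin{equation}\label{Rpt}
U_j\big(U^{p-1}-U_j^{p-1}\big)\le R\le U^p,\qquad RU\le U^{p+1}-\sum_jU_j^{p+1}.
\end{equation}
In particular $R^{1+m}\le RU$, and as $2/(1+m)>1$ we obtain
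\begin{equation}\label{Rint}
\int RU\le\I,\qquad\|R\|_{1+m}^2\le\I^{\frac2{1+m}}=o(1)\,\I .
\end{equation}
By convexity $U^p-U_i^p\ge pU_i^{p-1}(U-U_i)$. Multiplying by $U_i$, summing and integrating, we find
\begin{equation}\label{convex}
p\sum_{i\ne j}\int U_i^pU_j\le\I,
\end{equation}
where the sum is over ordered pairs. Next, $\langle U_i,U_j\rangle=\int U_i^pU_j+\langle a_i,U_j\rangle$. Since $a_i\in g_i\Ker_i$ and all norms on $\Ker_i$ are equivalent,
\[
|\Delta a_i|=p(g_iV_i)^{p-1}|a_i|\le C\|a_i\|\,U_i^p .
\]
Thus $\langle U_i,U_j\rangle=(1+o(1))\int U_i^pU_j$. Because $2p>p+1$, \eqref{convex} yields
\begin{equation}\label{gain}
J(U)-\sum_jJ(U_j)=\frac12\sum_{i\ne j}\langle U_i,U_j\rangle-\frac{\I}{p+1}\le\Big(\frac{1+o(1)}{2p}-\frac1{p+1}\Big)\I\le-c\,\I .
\end{equation}

\smallskip
\emph{Step 3: the remainder.} We have $v^p-U^p=bw$ with $b=p\int_0^1(U+sw)^{p-1}\dd s$. By \eqref{sep}, $b-p\sum_j(g_jV_j)^{p-1}\to0$ in $L^{(p+1)/(p-1)}$. Hence $w-\G(v^p-U^p)=Lw+o(1)\|w\|$ in $H$. Apply $\Pi$ to \eqref{Jv}, which removes the $a_j$, and use Lemma \ref{L:lin}. This gives
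\begin{equation}\label{west}
\|w\|\le C\big(\delta+\|R\|_{1+m}\big).
\end{equation}
By the convexity of $\int|v|^{p+1}$, the orthogonality $\langle a_j,w\rangle=0$ and \eqref{Rint},
\begin{equation}\label{JvU}
J(v)-J(U)\le\langle J'(U),w\rangle+\tfrac12\|w\|^2=-\int Rw+\tfrac12\|w\|^2\le C\delta^2+o(1)\,\I .
\end{equation}

\smallskip
\emph{Step 4: the components along the kernels.} We claim that
\begin{equation}\label{aest}
\sum_j\|a_j\|\le C(\delta+\I).
\end{equation}
Fix $j$ and a unit vector $\zeta\in\Ker_j$, and let $Z=g_j\sU_j'(z_j)\zeta$. By \eqref{red3} we have $\|Z\|\le C$, $|Z|\le CU_j$ and, since $w\perp g_j\Ker_j$,
\[
\langle w,Z\rangle=p\int U_j^{p-1}wZ .
\]
Pairing \eqref{Jv} with $Z$ therefore gives
\begin{equation}\label{pair}
\sum_i\langle a_i,Z\rangle=\langle J'(v),Z\rangle+\int RZ+\int\big(v^p-U^p-pU_j^{p-1}w\big)Z .
\end{equation}
Considering separately $|w|\le U/2$ and $|w|>U/2$, one checks that
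\[
U\,|v^p-U^p-pU^{p-1}w|\le C(U+|w|)^{p-1}w^2 .
\]
With the first inequality in \eqref{Rpt}, it follows that
\[
\big|v^p-U^p-pU_j^{p-1}w\big|\,|Z|\le C(U+|w|)^{p-1}w^2+CR|w| .
\]
By \eqref{Rint} and \eqref{west}, the right-hand side of \eqref{pair} is thus bounded by
\[
C\big(\delta+\I+\|w\|^2+\|R\|_{1+m}\|w\|\big)\le C(\delta+\I).
\]
By \eqref{red3} and \eqref{sep}, the left-hand side equals $\langle a_j,g_j\zeta\rangle+o(1)\sum_{i\ne j}\|a_i\|$, uniformly in $\zeta$. Taking the supremum over $\zeta$ and summing over $j$ proves \eqref{aest}.

\smallskip
\emph{Step 5: conclusion.} Combining \eqref{JvU}, \eqref{gain}, \eqref{red2} and \eqref{aest}, we get
\[
J(v)-\sum_jJ(V_j)\le C\delta^2+C(\delta+\I)^{1+\theta}+o(1)\,\I-c\,\I .
\]
Since $\I\to0$ and $\theta>0$, the last term absorbs all the other terms in $\I$ for large $n$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:LS}]
If the statement fails, there are $v_n\ge0$ such that $\delta_n=\|J'(v_n)\|$ satisfies
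\[
\delta_n^{1+1/n}<J(v_n)-\ell\le1/n .
\]
Then $\delta_n\to0$ and $J(v_n)\to\ell$. The identity
\begin{equation}\label{Nehari}
\Big(\frac12-\frac1{p+1}\Big)\|v\|^2=J(v)-\frac1{p+1}\langle J'(v),v\rangle
\end{equation}
shows that $v_n$ is bounded in $H$. Lemma \ref{L:PS} gives \eqref{decomp} along a subsequence, with $\sum_jJ(V_j)=\ell$, so that $k\ge1$. By Lemma \ref{L:multi}, $\delta_n^{1+1/n}<C\delta_n^{1+\theta}$ for some fixed $C,\theta>0$. This is impossible for large $n$.
\end{proof}

\begin{rem}
Proposition \ref{P:LS} shows that no interval $(\ell,\ell+\theta]$ as above contains the energy of a stationary profile. In view of \eqref{quantum}, the set $\{J(V):V\in\St\}$ is therefore \emph{well ordered}.
\end{rem}

\section{Strong convergence of the rescaled solution to a stationary profile}\label{sec:conv}

We shall see in Lemma \ref{L:BH} that $0<T<\infty$. We compare $u$ with the time factor of separable solutions by setting
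\begin{equation}\label{resc}
u(x,t)=\big[(1-m)(T-t)\big]^{\frac1{1-m}}\,v^p(x,\tau),\qquad\tau=-\frac1{1-m}\log\Big(1-\frac tT\Big).
\end{equation}
Then $u/\mathcal V=(v/V)^p$, and
\begin{equation}\label{veq}
\partial_\tau v^p=\Delta v+v^p\qquad\text{on } M\times(0,\infty).
\end{equation}
We write $\psi=v^{(p+1)/2}$ and $\D(\tau)=\|\partial_\tau\psi(\tau)\|_2$. The result of this section is the following.

\begin{pro}\label{P:conv}
Under the assumptions of Theorem \ref{T1}, there are $V\in\St$ and $C,\gamma>0$ such that
\[
\big\|v^{\frac{p+1}2}(\tau)-V^{\frac{p+1}2}\big\|_2\le C\tau^{-\gamma}\qquad\forall\tau\ge1 .
\]
\end{pro}

We first record the estimates of Berryman and Holland \cite{BH}, which do not require (C).

\begin{lem}\label{L:BH}
Assume {\rm(S)}, \eqref{range} and \eqref{data}. Then $0<T<\infty$, and there is $C>0$ such that
\begin{gather}
S^{\frac1{p-1}}\le\|v(\tau)\|_{p+1}\le C,\qquad\|v(\tau)\|\le C\qquad\forall\tau\ge1,\label{bounds}\\
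J(v(\tau_2))+\kappa\int_{\tau_1}^{\tau_2}\D^2\,\dd\tau\le J(v(\tau_1))\qquad\forall\,0<\tau_1<\tau_2,\label{diss}\\
\|J'(v(\tau))\|\le C\D(\tau)\qquad\text{for a.e. }\tau\ge1 .\label{grad}
\end{gather}
\end{lem}

\begin{proof}
We have $T>0$ because $u\ge u_n$. Let $E=\|u^m\|^2$ and $Y=\|u\|_{1+m}^{1+m}$. Then $Y'=-(1+m)E$ and $|Y'|\le2Y^{1/2}\|\partial_tu^{(1+m)/2}\|_2$. As long as $Y>0$, \eqref{EI} thus gives
\[
\dd E\le\frac{2m}{1+m}\,E\,\frac{Y'}Y\,\dd t
\]
in the sense of measures. So the quotient $Q=\|u^m\|^2/\|u^m\|_{p+1}^2=EY^{-2m/(1+m)}$ is nonincreasing, and $Q\ge S$. Since $\big(Y^{(1-m)/(1+m)}\big)'=-(1-m)Q$, the time $T$ is finite and
\[
\|v(\tau)\|_{p+1}^{p-1}=\frac1{T-t}\int_t^TQ,\qquad\|v(\tau)\|^2=Q(t)\|v(\tau)\|_{p+1}^2 .
\]
This proves \eqref{bounds}.

Now let $e=\frac12\|v\|^2$ and $\mathcal M=\|\psi\|_2^2$. In the variables \eqref{resc}, inequality \eqref{EI} and the identity for $Y'$ read
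\[
\dd e\le\Big(2me-\kappa\big\|\partial_\tau\psi-\tfrac{1+m}2\psi\big\|_2^2\Big)\dd\tau,\qquad\mathcal M'=(1+m)(\mathcal M-2e).
\]
Expanding the square gives $\dd e\le\big(-\kappa\D^2+\frac1{p+1}\mathcal M'\big)\dd\tau$, which is \eqref{diss}. Finally,
\[
J'(v)=-\G\,\partial_\tau v^p=-\tfrac{2p}{p+1}\,\G\big(v^{\frac{p-1}2}\partial_\tau\psi\big),
\]
so \eqref{grad} follows from H\"older's inequality and \eqref{bounds}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:conv}]
By Lemma \ref{L:BH}, $J(v(\tau))$ decreases to a finite limit $\ell$, and $F(\tau)=\int_\tau^\infty\D^2$ is finite. There are thus times $\tau_n\to\infty$ with $J'(v(\tau_n))\to0$, and \eqref{Nehari} and \eqref{bounds} show that $\ell>0$. Let $\theta$ be given by Proposition \ref{P:LS}. For a.e.\ large $\tau$,
\begin{equation}\label{F}
\kappa F(\tau)\le J(v(\tau))-\ell\le C\D(\tau)^{1+\theta}.
\end{equation}
If $F$ vanishes at some time, $v$ is constant from then on. Otherwise \eqref{F} and $F'=-\D^2$ give
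\[
-F'\ge cF^{\frac2{1+\theta}},\qquad-\big(F^{\frac\theta{1+\theta}}\big)'\ge c\,\D .
\]
The first inequality yields $F(\tau)\le C\tau^{-(1+\theta)/(1-\theta)}$, and then the second yields
\[
\int_\tau^\infty\D\le C\tau^{-\gamma},\qquad\gamma=\frac\theta{1-\theta}.
\]
Hence $\psi(\tau)$ converges in $L^2$ at this rate. Write its limit as $V^{(p+1)/2}$. Then $v(\tau)\to V$ in $L^{p+1}$ and weakly in $H$, and $V\ne0$ by \eqref{bounds}. Passing to the limit along $\tau_n$ shows that $V\in\St$.
\end{proof}

\begin{rem}\label{rem:exp}
Suppose that $\St$ contains a $C^1$ submanifold of $H$ through $V$ with tangent space $\Ker$. By the uniqueness part of the implicit function theorem in $H$, we then have $\sU(z)\in\St$ for small $z$, so \eqref{red2} holds with $\theta=1$. Lemma \ref{L:multi} with $k=1$ gives $J(f)-J(V)\le C\|J'(f)\|^2$ for nonnegative $f$ near $V$ in $H$. Since $v-V=J'(v)+\G(v^p-V^p)$, we have $J(V)=\ell$, and $v(\tau)$ is near $V$ whenever $\tau$ is large and $\D(\tau)$ is small. Thus \eqref{F} holds with $\theta=1$, and the convergence is exponential in $\tau$. The next two sections preserve the rate, so the right-hand side of \eqref{main} can be replaced by $C_k(T-t)^\gamma$ for some $\gamma>0$.
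\end{rem}

\section{Results for the relative error}\label{sec:rel}

We now pass from an integral norm to the uniform norm of the relative error. Estimates of this type on bounded domains are due to Bonforte and Figalli \cite{BF}. The proof below uses nothing about $M$ except \eqref{Sob}. We compare $v$ with a moving multiple of $V$, and show that the part of $v$ lying on the wrong side of it becomes extinct in a short time.

\begin{pro}\label{P:rel}
Let $\tau_*=1/(4p)$. There is $c_0=c_0(p,S)>0$ such that, for all $V\in\St$, $\tau_0>0$ and $\delta\in(0,1]$,
\[
\big\|v^{\frac{p+1}2}(\tau_0)-V^{\frac{p+1}2}\big\|_2\le c_0\delta
\quad\Longrightarrow\quad
e^{-\delta}V\le v(\tau_0+\tau_*)\le e^\delta V .
\]
\end{pro}

For $a\ge0$ and $b>0$ let
\[
\Phi(a,b)=p\int_b^as^{p-1}(s-b)\,\dd s=\frac p{p+1}\big(a^{p+1}-b^{p+1}\big)-b(a^p-b^p).
\]
Up to factors depending on $p$, this quantity is comparable to each of
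\begin{equation}\label{comp}
\max\{a,b\}^{p-1}(a-b)^2,\qquad(a^p-b^p)(a-b),\qquad\big(a^{\frac{p+1}2}-b^{\frac{p+1}2}\big)^2 .
\end{equation}
As a function of $(a^p,b)$, it has partial derivatives $a-b$ and $b^p-a^p$. Both vanish at $a=b$, so $\Phi\,\chi_{\{\pm(a-b)>0\}}$ is of class $C^1$ in these variables.

\begin{lem}\label{L:interp}
Let $f,W\in H$ with $f\ge0$ and $W>0$, and let $y$ be either $(f-W)_+$ or $(W-f)_+$. Set $Y=\int_{\{y>0\}}\Phi(f,W)$ and $\beta=\frac{3p-1}{2p}>1$. There is $c=c(p,S)>0$ such that, for all $\delta\in(0,1]$,
\[
\Lambda:=\delta^{-2}\Big(\|y\|^2+\frac\delta2\int W^py\Big)\ge\min\big\{1,\,c\,(\delta^{-2}Y)^{1/\beta}\big\}.
\]
\end{lem}

\begin{proof}
We may assume that $\Lambda\le1$. We have $\|y\|_{p+1}\le C\delta\Lambda^{1/2}$ and $\int W^py\le2\delta\Lambda$. By \eqref{comp} and H\"older's inequality,
\begin{align*}
Y\le C\int\big(y^{p+1}+W^{p-1}y^2\big)
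&\le C\|y\|_{p+1}^{p+1}+C\Big(\int W^py\Big)^{\frac{p-1}p}\|y\|_{p+1}^{\frac{p+1}p}\\
&\le C\delta^{p+1}\Lambda^{\frac{p+1}2}+C\delta^2\Lambda^\beta .
\end{align*}
Since $\frac{p+1}2\ge\beta$, we get $Y\le C\delta^2\Lambda^\beta$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:rel}]
Translate time so that $\tau_0=0$. For either choice of sign, and for $\tau\in[0,\tau_*]$, let
\[
W=e^{\pm\delta\tau}V,\qquad y=\big(\pm(v-W)\big)_+,\qquad Y(\tau)=\int_{\{y>0\}}\Phi(v,W).
\]
Then $\partial_\tau W=\pm\delta W$ and $-\Delta W=e^{\mp(p-1)\delta\tau}W^p$. The function $Y$ is absolutely continuous, and by \eqref{veq}
\begin{align*}
Y'&=\pm\int y\,\partial_\tau v^p-\delta\int_{\{y>0\}}|v^p-W^p|\,W\\
&=-\|y\|^2+\int|v^p-W^p|\,y+\big|e^{\mp(p-1)\delta\tau}-1\big|\int W^py-\delta\int_{\{y>0\}}|v^p-W^p|\,W .
\end{align*}
We have $|v^p-W^p|\ge W^{p-1}|v-W|$, and $|e^{\mp(p-1)\delta\tau}-1|\le\delta/2$ by the choice of $\tau_*$. With \eqref{comp}, this gives
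\[
Y'\le-\|y\|^2-\frac\delta2\int W^py+CY .
\]
By Lemma \ref{L:interp}, $\xi=\delta^{-2}Y$ satisfies
\[
\xi'\le-\min\{1,c\,\xi^{1/\beta}\}+C\xi,
\]
with constants depending only on $p$ and $S$. Since $1/\beta<1$, there is $\xi_0=\xi_0(p,S)>0$ such that $\xi(0)\le\xi_0$ forces $\xi(\tau_*)=0$. By \eqref{comp}, $\xi(0)\le Cc_0^2$. So for small $c_0$ we have $y(\tau_*)=0$ for both signs.
\end{proof}

\begin{cor}\label{C:rel}
Under the assumptions of Theorem \ref{T1}, let $V$ and $\gamma$ be as in Proposition \ref{P:conv}. For every $\tau_0>0$ there are $c,C>0$ such that
\[
cV\le v(\tau)\le CV,\qquad\|v(\tau)/V-1\|_\infty\le C\tau^{-\gamma}\qquad\forall\tau\ge\tau_0 .
\]
\end{cor}

\begin{proof}
For large $\tau$, say $\tau\ge\tau_1$, this follows from Propositions \ref{P:conv} and \ref{P:rel}. The lower bound extends to $[\tau_0,\tau_1]$ by \eqref{BC}. It remains to prove that $u^m\le CV$ for $t\in[\varepsilon,T)$, for any given $\varepsilon>0$.

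Let $W=Ae^tV$ with $A\ge1$, and define $y=(u^m-W)_+$ and $Y(t)=\int_{\{y>0\}}\Phi(u^m,W)$. Since $W$ is superharmonic, the computation above and Lemma \ref{L:interp} with $\delta=1$ give
\[
Y'\le-\|y\|^2-\int W^py\le-\min\{1,cY^{1/\beta}\},
\]
with $c$ independent of $A$. By dominated convergence, $Y(\varepsilon/2)\to0$ as $A\to\infty$. Hence, for large $A$, $Y(t)=0$ for all $t\ge\varepsilon$.
\end{proof}

\section{Results for derivatives}\label{sec:der}

Equation \eqref{veq} becomes singular at infinity, where $v$ is small. As in \cite{DKV,GM}, this is remedied by a local rescaling of time.

\begin{lem}\label{L:der}
Under the assumptions of Theorem \ref{T1}, for all $\tau_0>0$ and $k\ge0$ there is $C>0$ such that $|\nabla^kV|\le CV$ and
\[
\big\|\nabla^k\big(v(\tau)/V-1\big)\big\|_\infty\le C\sup_{\tau-\tau_0\le s\le\tau}\|v(s)/V-1\|_\infty\qquad\forall\tau\ge2\tau_0 .
\]
\end{lem}

\begin{proof}
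By (C) there is $\rho>0$ such that, in normal coordinates on any ball $B=B(x_0,\rho)$, the metric is uniformly elliptic and its derivatives of each order are bounded independently of $x_0$. Let $\mu=V(x_0)\le\|V\|_\infty$ and $\widetilde V=V/\mu$. Since $\Delta V+V^{p-1}V=0$ has a bounded potential, the Harnack inequality bounds $\widetilde V$ above and below on $B$, uniformly in $x_0$. Interior estimates for $-\Delta\widetilde V=\mu^{p-1}\widetilde V^p$ then bound its derivatives. This proves the first claim.

On $B\times(-s_0,0]$, where $s_0=\tau_0\|V\|_\infty^{1-p}$, the function $\tilde v(x,s)=\mu^{-1}v(x,\tau+\mu^{p-1}s)$ solves
\[
\partial_s\tilde v^p=\Delta\tilde v+\mu^{p-1}\tilde v^p .
\]
By Corollary \ref{C:rel}, it lies between two positive constants independent of $x_0$ and $\tau$. The equation is therefore uniformly parabolic. The De Giorgi--Nash and Schauder estimates \cite{LSU} bound all derivatives of $\tilde v$ on smaller cylinders, uniformly in $x_0$ and $\tau$. The difference $\phi=\tilde v-\widetilde V$ solves
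\[
p\,\tilde v^{p-1}\partial_s\phi=\Delta\phi+\mu^{p-1}\Big(p\int_0^1(\widetilde V+r\phi)^{p-1}\dd r\Big)\phi,
\]
a linear equation with uniformly smooth coefficients. Hence $|\nabla^k\phi(x_0,0)|\le C\sup|\phi|$ for every $k$. Since $v/V-1=\phi/\widetilde V$, the second claim follows.
\end{proof}

\begin{proof}[Proof of Theorems \ref{T1} and \ref{T2}]
Since $u/\mathcal V=(v/V)^p$, estimate \eqref{main} follows from Corollary \ref{C:rel}, Lemma \ref{L:der} and the definition of $\tau$. The same two results give $u\ge c\mathcal V$ and $|\nabla^ku|\le C\mathcal V$ on $M\times[\varepsilon,T)$. By Lemma \ref{L:V}, this is \eqref{GHP}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C1}]
The extinction times agree, so the rescaled solutions satisfy $v\le\tilde v$, and their limits satisfy $V\le\widetilde V$. Testing the equation for each limit with the other gives $\int V\widetilde V(\widetilde V^{p-1}-V^{p-1})=0$, so $V=\widetilde V$. The function $\Theta(\tau)=\int(\tilde v^p-v^p)V$ is nonnegative and tends to zero. For large $\tau$ we have $pv^{p-1}\ge V^{p-1}$, and hence
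\[
\Theta'=\int(\tilde v^p-v^p)V-\int(\tilde v-v)V^p\ge0 .
\]
Thus $\Theta$ vanishes for large $\tau$, that is, $u=\tilde u$ near $T$. Both solutions are smooth and positive on $M\times(0,T)$, so $\tilde u^m-u^m\ge0$ solves a linear parabolic equation with smooth coefficients. By the strong maximum principle it vanishes identically. Letting $t\to0$ gives $u_0=\tilde u_0$.
\end{proof}

\section{Results on the absence of profiles}\label{sec:no}

Our nonexistence results come from a Pohozaev identity. The vector fields involved are unbounded, but the gradient inequality lets us dispense with cut-off functions and decay estimates.

\begin{lem}\label{L:Poh}
Let $(M,\mathsf h)$ satisfy \eqref{Sob}. Let $(\varphi_s)_{s\in\mathbb R}$ be a smooth flow of diffeomorphisms with $e^{-C|s|}\mathsf h\le\varphi_s^*\mathsf h\le e^{C|s|}\mathsf h$. Let $V\in\St$ and $V_s=V\circ\varphi_s^{-1}$. If $s\mapsto J(V_s)$ is differentiable at $0$, then its derivative there is zero.
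\end{lem}

\begin{proof}
The operators $f\mapsto f\circ\varphi_s^{-1}$ are uniformly bounded on $H$ for $|s|\le1$, so $V_s\to V$ in $H$ as $s\to0$, by density of $C^\infty_c(M)$. The function $V_s$ solves \eqref{LE} for the metric $\varphi_{-s}^*\mathsf h$, whence $\|J'(V_s)\|\le C|s|$. Lemma \ref{L:multi} with $k=1$ gives $J(V_s)-J(V)\le C|s|^{1+\theta}$ along a sequence $s\downarrow0$ and along a sequence $s\uparrow0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
Take the half-space model, with $\mathsf h_0=x_N^{-2}|\dd x|^2$. The function $b=\log x_N$ has gradient of length one, and all its covariant derivatives are bounded. Define
\[
\mathsf h_\epsilon=e^{2\omega(b)}\mathsf h_0,\qquad\omega(b)=\epsilon\arctan(\epsilon b),\qquad\eta=\omega'(b)=\frac{\epsilon^2}{1+\epsilon^2b^2}.
\]
Then $\mathsf h_\epsilon\to\mathsf h_0$ uniformly with all derivatives, so the sectional curvatures tend uniformly to $-1$. The Poincar\'e inequality and (S), with $D=\infty$, hold with constants independent of small $\epsilon$. Moreover $\eta>0$ and $|\nabla\eta|\le2\epsilon\eta$.

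Suppose that $V\in\St$ for the metric $\mathsf h_\epsilon$. The dilations $\varphi_s(x)=e^sx$ are isometries of $\mathsf h_0$ and send $b$ to $b+s$. Hence
\[
J(V_s)=\int\Big(\frac12e^{(N-2)\omega(b+s)}|\nabla V|_{\mathsf h_0}^2-\frac{e^{N\omega(b+s)}}{p+1}V^{p+1}\Big)\dd\mathrm{vol}_{\mathsf h_0}.
\]
Lemma \ref{L:Poh} gives, with norms and integrals now referring to $\mathsf h_\epsilon$,
\begin{equation}\label{Poh}
\frac{N-2}2\int\eta|\nabla V|^2=\frac N{p+1}\int\eta V^{p+1}.
\end{equation}
For small $\epsilon$, the Poincar\'e inequality applied to $\sqrt\eta\,V$ yields $\int\eta V^2\le C\int\eta|\nabla V|^2$. Testing \eqref{LE} with $\eta V$, we then find
\[
\int\eta V^{p+1}=\int\eta|\nabla V|^2+\int V\,\nabla\eta\cdot\nabla V\ge(1-C\epsilon)\int\eta|\nabla V|^2,
\]
with $C$ independent of $V$ and $\epsilon$. Since $\frac{N-2}2<\frac N{p+1}$, this contradicts \eqref{Poh} for small $\epsilon$. Thus $\St=\emptyset$.

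Now let $v$ be any rescaled solution and let $\tau_n\to\infty$. By Lemma \ref{L:BH}, $\D\in L^2(1,\infty)$. So there are $\tau_n'\in[\tau_n,\tau_n+1]$ with $J'(v(\tau_n'))\to0$, and $\|\psi(\tau_n)-\psi(\tau_n')\|_2\to0$. Every weak limit of $v(\tau_n')$ in $H$ is a nonnegative solution to \eqref{LE}, and is therefore zero. By Rellich's theorem $v(\tau_n')\to0$ in $L^{p+1}_{\rm loc}$, and the same follows for $v(\tau_n)$. Together with \eqref{bounds}, this completes the proof.
\end{proof}

\begin{rem}\label{rem:heis}
Let $M$ be the three-dimensional Heisenberg group, with the left-invariant metric for which $X_1$, $X_2$ and $X_3=[X_1,X_2]$ are orthonormal. Here $D=4$, and Theorem \ref{T1} applies for $\frac15<m<\frac13$. For $m=\frac13$, inequality \eqref{Sob} still holds \cite{VSC}, so Lemma \ref{L:Poh} applies to the group dilations. For $V\in\St$ they give
\[
J(V_s)=\frac{e^{2s}}2\int\big(|X_1V|^2+|X_2V|^2\big)+\frac12\int|X_3V|^2-\frac{e^{4s}}4\int V^4 .
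\]
By \eqref{quantum}, the derivative at $s=0$ is $-\int|X_3V|^2$. Thus $X_3V=0$, which is impossible for $0\ne V\in L^4$. Hence $\St=\emptyset$ at the upper endpoint of \eqref{range}.
\end{rem}

\begin{rem}\label{rem:nilp}
Let $M$ be a regular covering of a closed manifold. If the deck group is not virtually nilpotent, then $D=\infty$, and Theorem \ref{T1} covers all $m\in(m_s,1)$. If it is virtually nilpotent, then $\operatorname{Vol}B(o,r)\le Cr^d$ for some $d\ge1$ and all $r\ge1$. In this case the argument of Herrero and Pierre \cite{HP} excludes extinction for $m>1-1/d$. Indeed, bounded geometry provides cut-off functions $\zeta_r$, equal to one on $B(o,r)$ and supported in $B(o,Cr)$, with $|\Delta\zeta_r|\le Cr^{-1}\zeta_r^m$. For any nonnegative solution, H\"older's inequality gives
\[
\Big|\frac{\dd}{\dd t}\Big(\int u\,\zeta_r\Big)^{1-m}\Big|\le Cr^{d(1-m)-1}.
\]
The right-hand side tends to zero as $r\to\infty$, so mass is conserved.
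\end{rem}

\end{document}
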